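\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\head}[1]{\par\vspace{0.2cm}\noindent{\bf #1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{problem}{Problem}

\begin{document}
\title{Pseudoplane arrangements mod flips}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that flips of simple pseudoplane arrangements in projective 3-space can simulate any Boolean formula. Consequently, flip equivalence of uniform oriented matroids is PSPACE-complete in every fixed rank $r\geq4$, and $2^{cn}$ flips may be needed to connect two arrangements of $n$ pseudoplanes.
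\end{abstract}

\section{Introduction and statements}

\head{Cubications and flips.}
A cubication of a $d$-manifold is dual to a generic immersion of a hypersurface. A cubical flip exchanges two complementary balls in the boundary of a $(d+1)$-cube. Funar conjectured that marked cubications modulo flips are classified by the cobordism class of the dual immersion \cite{F1}. He proved this for surfaces, and asked for an algorithm that finds the flips \cite{F2}. Adiprasito and Liu proved the conjecture in all dimensions \cite{AL}.

Most flips change the number of cubes or the topology of the sheets. We study the one that changes neither. It replaces the cubes around a vertex of the $(d+1)$-cube by those around the opposite vertex, and so pushes a sheet across a simplex. This is the move $b_3$ of \cite{F2}, and the flip of the theory of zonotopal tilings \cite{Z}.

\head{Arrangements.}
The basic immersions on which this flip acts are the simple arrangements of pseudohyperplanes in $\R\mathbb P^{r-1}$. We always take the pseudohyperplanes to be labelled by a finite set $E$, and their lifts to the sphere to be cooriented. Such arrangements correspond to uniform oriented matroids of rank $r$, and we only use the following description (\cite{B}, Theorem 3.6.2 and Sections 5.2, 7.3).

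Let $\chi$ be an alternating function with values $\pm1$ on $r$-tuples of distinct elements of $E$. For an $(r-2)$-tuple $L$ write $[a,b]=\chi(L,a,b)$. The {\em relation} $(L;a,b,c,d)$ is the condition that the three {\em terms}
\[ [a,b][c,d],\qquad -[a,c][b,d],\qquad [a,d][b,c] \]
are not all equal. We call $\chi$ a {\em chirotope} if all relations hold. An arrangement is a chirotope up to a global sign. A {\em flip}, also called a mutation, joins two chirotopes that differ on exactly one $r$-subset. We write $d$ for the distance in the flip graph, with $d=\infty$ between different components.

\head{The flip problem.}
By Ringel's theorem any two arrangements of $n$ pseudolines are related by flips (\cite{Ri}; see \cite{KM} for the labelled version). The same holds for straight arrangements in any dimension \cite{RS}. Two arrangements of $n$ pseudoplanes are cobordant immersions, so by \cite{AL} their cubications are related by general cubical flips. The question is what happens if one has to stay among arrangements.

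\begin{problem}
When are two simple arrangements related by flips, and how many flips are needed?
\end{problem}

Cordovil and Las Vergnas conjectured that the answer to the first question is ``always'' (see \cite{RS}).

\head{Related work.}
The conjecture holds for $n\leq9$ \cite{KM}. Gu and Knauer recently disproved it in ranks $r\geq7$ \cite{GK}. Earlier, Richter-Gebert found a pseudoplane that takes part in no flip \cite{RG}. Mn\"ev and Richter-Gebert \cite{MR} and Liu \cite{L} found disconnected flip graphs in which a deletion or a contraction is held fixed. Marc proved that computing flip distances is NP-hard \cite{M}. These results leave room for a classification by a simple invariant, as in \cite{F2}. We show that no such classification should be expected.

\head{The main result.}
Let $\Phi$ be a Boolean formula in conjunctive form, each clause of which has at most three literals, on distinct variables. Let $|\Phi|$ be its number of variables and clauses. The {\em solution graph} of $\Phi$ has the satisfying assignments as vertices. Two of them are adjacent if they differ in one variable. We write $d$ for its distance too.

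\begin{theorem}\label{main}
Fix $r\geq4$. One can associate to each formula $\Phi$ a set $E$ of $n=O(|\Phi|)$ elements, and to each solution $a$ a simple arrangement $\mathcal A_a$ in $\R\mathbb P^{r-1}$ labelled by $E$, so that
\[ d(a,b)\ \leq\ d(\mathcal A_a,\mathcal A_b)\ \leq\ C\,n^{r-2}\,d(a,b) \]
for all solutions $a,b$. Here $C$ depends only on $r$, and $\mathcal A_a$ is computed from $\Phi$ and $a$ in polynomial time. In particular $\mathcal A_a$ and $\mathcal A_b$ are related by flips if and only if $a$ and $b$ lie in the same component of the solution graph.
\end{theorem}

\begin{corollary}\label{pspace}
For every fixed $r\geq4$ it is PSPACE-complete to decide whether two uniform oriented matroids of rank $r$ are related by flips.
\end{corollary}

\begin{corollary}\label{exp}
For every $r\geq4$ there is $c>0$ such that, for all large $n$, some two simple arrangements of $n$ pseudohyperplanes in $\R\mathbb P^{r-1}$ are related by flips, but not by fewer than $2^{cn}$ flips.
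\end{corollary}

By Ringel's theorem the bound $r\geq4$ in Corollary \ref{pspace} is sharp. Unless $\mathrm P=\mathrm{PSPACE}$, flip classes of pseudoplane arrangements have no complete invariant computable in polynomial time.

\section{Outline of the proof}

Until Section \ref{higher} the rank is four.

\head{Decorated graphs.}
Let $\lambda$ be the last coordinate on $\R^5$, and let $W=\ker\lambda$. A {\em decoration} of a finite simple graph $G$ consists of
\begin{itemize}
\item a vector $u_x$ with $\lambda(u_x)=1$ for each vertex $x$;
\item for each triangle $T$, a linear form $\phi_T$ on $\R^5$ that vanishes on the vectors of $T$.
\end{itemize}
We write $\langle T\rangle$ for the span of the vectors of a set $T$ of vertices. An oriented edge $xy$ gives the vector $w_{xy}=u_y-u_x\in W$, hence a plane in $\R\mathbb P^3$. The three planes of a triangle share a line. The form $\phi_T$ will say how to pull them apart, and $\ker\phi_T$ marks the point where they then meet.

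A complete subgraph $Q$ on four vertices is a {\em gate}. Its six planes share a point. The {\em value} of its face $Q-x$ is $\phi_{Q-x}(u_x)$. The gate is {\em balanced} if it has a positive and a negative value. A decoration is {\em admissible} if
\begin{itemize}
\item all gates are balanced;
\item any five vectors $u_x$ are independent, and so are the vectors $w_e$ of any forest with four edges;
\item $\phi_T(w_e)\neq0$ whenever the edge $e$ is not in $T$.
\end{itemize}

\head{The chirotope of a decoration.}
The ground set $E$ is the set of edges of $G$, with the convention that reversing an edge changes signs. A quadruple of edges is a forest, or contains a triangle, or is a 4-cycle.

For each vertex set $Q$ of a 4-cycle choose {\em weights} $\theta_x\neq 0$, $x\in Q$. We ask that their sum be zero, that no two have sum zero, and that $\theta_x$ have the sign of $\phi_{Q-x}(u_x)$ whenever $Q-x$ is a triangle. This is possible because gates are balanced, and because $Q$ contains at most two triangles if it is not a gate. We choose the weights by a fixed rule that depends only on these signs. Define
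\begin{align}
\chi(e_1,e_2,e_3,e_4)&=\sgn\det(w_{e_1},w_{e_2},w_{e_3},w_{e_4})&&\text{for a forest},\label{d1}\\
\chi(xy,xz,yz,e)&=\sgn\phi_{xyz}(w_e),\label{d2}\\
\chi(kx,ky,xm,ym)&=-\sgn(\theta_x+\theta_y).\label{d3}
\end{align}
Formulas (\ref{d2}) and (\ref{d3}) are compatible with all relabellings of the triangle and of the cycle.

\begin{proposition}\label{chir}
For an admissible decoration, $\chi$ is a chirotope.
\end{proposition}

\begin{proposition}\label{move}
Let two admissible decorations differ only in the form of one triangle $T$. Assume that each gate in which the value of $T$ changes sign is balanced by its three other faces. Then the two chirotopes are related by $O(|E|)$ flips.
\end{proposition}

Triangles will be our variables, and gates our clauses. The difficulty is to prevent flips from destroying this structure.

\head{Locked signs.}
In a relation that holds, one term is opposite to the other two. Its two quadruples are the {\em diagonals} of the relation. A family $\mathcal H$ of quadruples is {\em held} by a family $\mathcal S$ if each member of $\mathcal H$ is a diagonal of a relation whose six quadruples lie in $\mathcal H\cup\mathcal S$. The members of $\mathcal H$ are then also said to be held by $\mathcal S$. A quadruple held by the empty family is {\em locked}.

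Changing the sign of a diagonal alone violates its relation. By induction, {\em a locked quadruple keeps its sign along every sequence of flips}. A quadruple held by locked quadruples is locked.

We need three kinds of quadruples:
\begin{itemize}
\item the {\em flag} $(T;km)$, made of a triangle $T$ and an edge $km$ with $k\in T$, $m\notin T$;
\item the {\em star} $k(a,b,c,d)=\{ka,kb,kc,kd\}$;
\item the {\em fork} $\{kx,ka,kb,xq\}$, where $kxq$ is a triangle.
\end{itemize}
The {\em base} of the flag is $T$ and the base of the fork is $kxq$. A star has no base. The {\em sign} of the flag, in any chirotope, is $\chi(ki,kj,ij,km)$, where $T=kij$. These quadruples are {\em nondegenerate} if the vectors of their vertices are independent and, moreover, $\phi_T(u_m)\neq0$ for the flag and $\phi_{kxq}(u_a)\neq0$ for the fork.

\begin{proposition}\label{lock}
Let $B$ be a nondegenerate flag, star or fork in a decorated graph. One can add finitely many decorated vertices and triangles, the new vertices being joined only to each other and to vertices of $B$, so that:
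\begin{enumerate}
\item each new gate is balanced by faces that are new or equal to the base of $B$;
\item $B$ is locked for every admissible decoration, of the extended graph or of a larger one, whose vectors, new forms and base form are close enough to the given ones.
\end{enumerate}
The extension depends only on the vectors of $B$ and the form of its base.
\end{proposition}

Section \ref{sec3} proves the first two propositions and Section \ref{sec4} the third. Section \ref{sec5} encodes a formula.

Two ideas come from earlier work. The forcing of one triple line by three others through a point (Rule 1 below) is the mechanism of Liu's example \cite{L}, where the arrangement at infinity is held fixed from outside. The covering that removes unwanted gates in Section \ref{flags} is due to Hodkinson and Otto \cite{HO}.

\section{Arrangements from decorated graphs}\label{sec3}

A {\em piece} of $G$ is a triangle, or the subgraph induced on the vertices of a 4-cycle.

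\begin{lemma}\label{types}
For each relation $(L;a,b,c,d)$, either some term is a product of two forests, or all cycles of its six quadruples lie in one piece.
\end{lemma}

\begin{proof}
Contract the two edges of $L$. The quadruple $L+a+b$ is a forest exactly when $a,b$ become neither loops nor parallel. Suppose that no term is a product of two forests. Then one of $a,b,c,d$ is a loop, or three of them are parallel.

In the first case $L$ lies in a triangle $T$. Parallel edges join one vertex $m$ to $T$, and the three remaining edges contain at most one class of two or more parallel edges. The piece is $T$ or $T+m$. In the second case, if there is no loop, $L$ and the parallel edges span four vertices, and these give the piece.
\end{proof}

\begin{lemma}\label{model}
For each piece $P$ there are vectors $\xi_e\in W$, zero outside $P$, with the following property. For small $\varepsilon>0$ the determinants of the vectors $w_e+\varepsilon\xi_e$ have the signs $\chi$ on all forests, and on all quadruples whose cycle lies in $P$. The latter determinants have a nonzero term of order $\varepsilon$.
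\end{lemma}

\begin{proof}
Put $\tau_{xyz}=\xi_{xy}+\xi_{yz}+\xi_{zx}$. The determinant of $(xy,xz,yz,e)$ is $\varepsilon\psi_{xyz}(w_e)+O(\varepsilon^2)$, where
\[\psi_{xyz}=\det(w_{xy},w_{xz},\tau_{xyz},\cdot\,).\]
We extend $\psi_{xyz}$ to $\R^5$ so that it vanishes on $u_x$. It can be any form vanishing on the triangle. This settles the case where $P$ is a triangle.

Let now $P$ have vertices $k,x,y,m$. Rescale the forms of its triangles by positive factors, and choose forms on the missing faces, so that the four values are the weights. We add the missing edges for the duration of this proof.

Write $h=\det(w_{kx},w_{ky},w_{km},\cdot\,)$. The values of the forms $\psi$ at $m,y,x,k$ are
\[ -h(\tau_{kxy}),\quad h(\tau_{kxm}),\quad -h(\tau_{kym}),\quad h(\tau_{xym}). \]
Their sum is zero. Choose $\xi_{xy},\xi_{xm},\xi_{ym}$ so that $\psi=\phi$ on the three faces through $k$, and let the other $\xi_e$ vanish. Then $\psi_{xym}$ and $\phi_{xym}$ have the same value at $u_k$, so they differ on $W$ by a multiple of $h$. We may still add to $\xi_{xy}$ any combination of $w_{kx},w_{ky}$, and similarly for $\xi_{xm},\xi_{ym}$. This changes $\tau_{xym}$ by an arbitrary vector of $\ker h$, so we can arrange $\psi_{xym}=\phi_{xym}$.

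Finally, the determinant of $(kx,ky,xm,ym)$ is
\[\varepsilon\,h(\tau_{kym}-\tau_{kxm})+O(\varepsilon^2)=-\varepsilon(\theta_x+\theta_y)+O(\varepsilon^2).\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{chir}]
For real vectors the three terms of a relation, computed with determinants, add up to zero. If one term is a product of two forests, the identity for the vectors $w_e$ gives two such terms of opposite signs. Otherwise apply the identity to the vectors of Lemma \ref{model}, for the piece given by Lemma \ref{types}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{move}]
Rotate the first form into the second, by an angle at most $\pi$, in the plane of forms vanishing on $\langle T\rangle$. Each number $\phi_T(w_e)$ changes sign at most once, and between these moments the decoration is admissible.

At each of these moments, the edges concerned are either a single edge, or two or three edges joining one vertex $m$ to $T$. In the first case $\chi$ changes by one flip. In the second case the chirotopes $\chi_0,\chi_1$ before and after differ only on quadruples contained in the piece $P=T+m$.

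Let $\xi^0,\xi^1$ be given by Lemma \ref{model} for $P$ just before and just after. Interpolate linearly between them. For small $\varepsilon$ the signs of the forests stay constant along this path. So do the signs of the quadruples made of a triangle of $P$ and an edge outside $P$. After a small perturbation of the path of real vectors, the determinants inside $P$ change sign one at a time. Let $\chi_t$ have the signs of these determinants inside $P$, and the signs $\chi_0$ elsewhere.

We check that $\chi_t$ is a chirotope. A relation holds if it contains no quadruple inside $P$, if it has a term made of two forests, or if all its cycles lie in $P$. By the proof of Lemma \ref{types}, one case remains, up to reordering: $L+a$ is a triangle of $P$, the edge $b$ lies in $P$, and $c,d$ join a vertex outside $P$ to this triangle. Orient $c,d$ towards that vertex. Then $[a,c]=[a,d]$ and $[b,c]=[b,d]$, so the last two terms are opposite.

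There are at most $15$ quadruples inside $P$. Hence $\chi_0$ and $\chi_1$ are related by a bounded number of flips.
\end{proof}

\section{Locking a sign}\label{sec4}

\subsection{Three rules}

\begin{lemma}\label{rules}
The chirotope of an admissible decoration obeys the following rules.

{\em Rule 1.} Let $T+m$ be a gate whose three faces through $m$ have values of the same sign. Then the three flags $(T;km)$, $k\in T$, are held by the six flags $(kxm;ky)$, where $T=kxy$. We call the latter the {\em inputs} of the gate, and say that the gate {\em blocks} $T$.

{\em Rule 2.} Let $L=(ki,kj)$. On the projective line of $\R^5/\langle k,i,j\rangle$, represent an edge $ka$ by $u_a$, and the edge $ij$ by $\ker\phi_{kij}$. In a relation with four such edges, the diagonals correspond to the two pairs of points that separate each other.

{\em Rule 3.} Let $kla,klb,klc$ be triangles, and put $s_{ab}=\sgn\phi_{kla}(u_b)$, and so on. If $s_{ab}s_{ba}s_{bc}s_{cb}s_{ca}s_{ac}=1$, then the star $k(l,a,b,c)$ is held by the flags
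\[ (kla;kb),\ (kla;lb),\ (kla;kc),\ (klb;ka) \]
and the four flags obtained by exchanging $a$ and $c$.
\end{lemma}

\begin{proof}
For Rule 1 let $T=kxy$. Let $s_v$ be the sign of the value of the face opposite to $v$, and let $q=\chi(kx,ky,xm,ym)$. The terms of the relation $(kx,ky;\,xy,km,xm,ym)$ are
\begin{equation}\label{gate}
s_m q,\qquad s_m s_x,\qquad s_m s_y.
\end{equation}
Since $s_x=s_y$, the diagonals are $(T;km)$ and the 4-cycle. The other quadruples are $(T;xm)$, $(T;ym)$ and two inputs. Now let $k$ run through $T$.

In Rule 2, formulas (\ref{d1}) and (\ref{d2}) show that the brackets are the signs of the determinants of four vectors in a plane. The rule is then Ptolemy's identity.

For Rule 3 let $S=\{kl,ka,kb,kc\}$ and $S'=\{kl,ka,lb,kc\}$. In this order both have the same sign $D$. The terms of $(kl,ka;\,la,kb,lb,kc)$ are
\[ s_{ab}D,\qquad -s_{ab}D,\qquad s_{ac}s_{ba}. \]
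The first contains $S'$ and the second contains $S$. So $S$ is a diagonal if $Ds_{ab}s_{ba}s_{ac}=1$, and $S'$ is a diagonal otherwise. Exchange $a$ and $c$, which changes the sign of $D$. In this second relation $S$ is a diagonal if $Ds_{cb}s_{bc}s_{ca}=-1$, and $S'$ is one otherwise. By the hypothesis, one of the two relations has $S$ as a diagonal and the other has $S'$. Their remaining quadruples are the listed flags.
\end{proof}

\begin{lemma}\label{twelve}
In no chirotope on $E$ do the twelve flags of a gate all have the same sign.
\end{lemma}

\begin{proof}
If they all have the sign $s$, then (\ref{gate}) gives $\chi(kx,ky,xm,ym)=-s$ for every labelling of the gate. The labelling $(x,k,m,y)$ gives $\chi(xk,xm,ky,my)=-s$. But these two signs are opposite, since $\chi$ is alternating.
\end{proof}

\head{Conventions.}
The hypotheses of the rules, and the balance of a gate, are strict inequalities. We may therefore check them on a decoration that is not admissible, and apply the rules to nearby admissible ones. They are also invariant under the rescaling
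\[ u_x\mapsto\rho_xu_x,\qquad \phi_{xyz}\mapsto\rho_x\rho_y\rho_z\phi_{xyz}\qquad(\rho_x\neq0), \]
which multiplies the four values of a gate by the same number. So we may work with unit vectors. At the end we move the new vectors slightly off $W$, if necessary, and rescale to $\lambda=1$.

For a set of vertices, $\vol$ denotes the volume of the parallelotope spanned by their unit vectors. The {\em margin} of the flag $(T;km)$ is $|\phi_T(u_m)|/\|\phi_T\|$. It is at most the distance from $u_m$ to $\langle T\rangle$. It equals this distance if $\phi_T$ is proportional to the scalar product with the component of $u_m$ orthogonal to $\langle T\rangle$. We call such a form {\em orthogonal} at $m$.

We fix an absolute constant $0<c<1$ with the following property.
\begin{itemize}
\item[$(*)$] Given a subspace $V$ of dimension at most $5$ of a Euclidean space, and at most ten subspaces of smaller dimension, some unit vector of $V$ is at distance $>c$ from all of them.
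\end{itemize}
Such a constant exists: each of these subspaces is orthogonal to a unit vector of $V$, and ten thin equatorial bands do not cover a sphere.

\subsection{Stars and forks}

\begin{lemma}\label{cone}
Let $x$ be a vertex. For each neighbour $y$ let $\omega_y$ be an alternating bilinear form on $\R^5/\langle x,y\rangle$, and put
\[ \phi_{xyy'}=\omega_y(u_{y'},\cdot\,)+\omega_{y'}(u_y,\cdot\,). \]
After an arbitrarily small change of the $\omega_y$, every set $\{x,y,y',y''\}$ with independent vectors is balanced by its three faces through $x$.
\end{lemma}

\begin{proof}
The three values add up to zero, and each is a nonzero linear function of the forms $\omega_y$.
\end{proof}

\begin{lemma}\label{cut}
Let $k(l,i,j,m)$ be a nondegenerate star, with $l$ joined to $i,j,m$. Let $\omega$ be an alternating form of norm one on $\R^5/\langle k,l\rangle$, with $|\omega(u_y,u_{y'})|\geq\eta>0$ for distinct $y,y'\in\{i,j,m\}$. Suppose that
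\begin{equation}\label{omega}
\phi_{kli}=\omega(u_i,\cdot\,),\qquad \phi_{klj}=-\omega(u_j,\cdot\,),\qquad \phi_{klm}=-\omega(u_m,\cdot\,).
\end{equation}
Then one can add a vertex $x$, joined to these five, and forms on the triples through $x$, so that:
\begin{enumerate}
\item each set of four vertices containing $x$ is balanced by its faces through $x$;
\item the star is held by flags whose triangles contain $l$ or $x$, and whose edges all contain $k$, $l$ or $x$;
\item these flags have margin $>\frac{c\eta}{2}\min_y\vol(k,l,y)$, and $u_x$ is at distance $>c$ from the span of any two of the five vectors.
\end{enumerate}
\end{lemma}

\begin{proof}
Below, $y$ ranges over $i,j,m$. Choose signs $\sigma_j,\sigma_m$ such that $\phi_{kli}$ is positive on $\sigma_ju_j$ and on $\sigma_mu_m$. Put $z=\sigma_ju_j+\sigma_mu_m$. By $(*)$ there is a unit vector $u_x$ in the span of $u_k,u_l,z$ that satisfies the distance condition. Then $u_x\equiv\alpha z$ modulo $\langle k,l\rangle$, with $|\alpha|>c/2$. We have
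\begin{gather*}
\phi_{kli}(u_x)=\alpha\,(|\omega(u_i,u_j)|+|\omega(u_i,u_m)|),\\
\phi_{klj}(u_x)=-\alpha\sigma_m\,\omega(u_j,u_m),\qquad \phi_{klm}(u_x)=\alpha\sigma_j\,\omega(u_j,u_m).
\end{gather*}
Call these numbers $\beta_y$. They satisfy $|\beta_y|>c\eta/2$. Since $\|\phi_{kly}\|\leq1$, it follows that $\vol(k,l,y,x)>\frac{c\eta}{2}\vol(k,l,y)$.

Define $\phi_{klx}$ by $\phi_{klx}(u_y)=-\beta_y$ and $\phi_{klx}(u_k)=\phi_{klx}(u_l)=0$. It vanishes on $u_x$, because $\sigma_j\beta_j+\sigma_m\beta_m=0$. Let $\phi_{kxy}$ and $\phi_{lxy}$ be orthogonal at $l$ and at $k$ respectively, both with value $\beta_y/2$. Then each gate $\{k,l,x,y\}$ blocks $klx$.

These forms are of the type considered in Lemma \ref{cone}. Indeed, take $\omega_k=0$, take any $\omega_l$ with $\omega_l(u_k,\cdot\,)=\phi_{klx}$, and define $\omega_y$ by
\[ \omega_y(u_k,\cdot\,)=\phi_{kxy},\qquad \omega_y(u_l,\cdot\,)=\phi_{lxy}-\omega_l(u_y,\cdot\,). \]
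The last two equations are compatible, since $\beta_y/2+\beta_y/2-\beta_y=0$. Use Lemma \ref{cone} to define the remaining forms. A small perturbation of $u_x$ and of the forms $\omega_k,\omega_l,\omega_y$ gives (1), and preserves all the strict inequalities used here.

On the projective line of $\R^5/\langle k,l,i\rangle$, the points $u_x$ and $\ker\phi_{kli}$ separate $u_j$ from $u_m$. By Rule 2, our star is held by the flags $(kli;kj)$, $(kli;kx)$, $(kli;km)$ and the two stars $k(l,i,x,y)$, $y=j,m$.

Rule 3 applies to these two stars, with $b=x$. Indeed, $\phi_{kli}(u_y)=\phi_{kly}(u_i)$ by (\ref{omega}), and the other four signs form two opposite pairs. Among the flags required by Rule 3, those on $klx$ are held by the inputs of the gates $\{k,l,x,y\}$, by Rule 1.

Altogether the star is held by these inputs and by the flags $(kli;ky)$ and $(kly;ki)$, $y=j,m$. Their margins are at least $|\beta_y|$, $\vol(k,l,y,x)$ or $\eta$. This proves (2) and (3).
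\end{proof}

\begin{lemma}\label{star}
A nondegenerate star is held by nondegenerate flags on new triangles, in an extension whose new gates are balanced by new faces.
\end{lemma}

\begin{proof}
Let the star be $k(a,b,c,d)$. The points $u_c,u_d$ cut the projective line of $\R^5/\langle k,a,b\rangle$ into two arcs. Add two generic vertices $l,l'$, one in each arc, both joined to $k,a,b,c,d$. By Rule 2, the stars $k(a,b,c,d)$ and $k(a,b,l,l')$ are held by $k(l,a,b,c)$, $k(l,a,b,d)$ and the two similar stars with $l'$.

Choose a generic alternating form $\omega$ on $\R^5/\langle k,l\rangle$. Put $\phi_{kla}=\omega(u_a,\cdot\,)$, and $\phi_{kly}=-\omega(u_y,\cdot\,)$ for $y=b,c,d$. Apply Lemma \ref{cut} to the two stars through $l$. Define the other forms through $l$ by Lemma \ref{cone}, with $\omega_k=0$ and $\omega_y(u_k,\cdot\,)=\phi_{kly}$, and perturb slightly. Do the same for $l'$.
\end{proof}

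\begin{lemma}\label{fork}
Let $F=\{kx,ka,kb,xq\}$ be a nondegenerate fork. One can add a vertex $y$, joined to $k$ and $x$ only, so that $F$ is held by nondegenerate stars and by nondegenerate flags on $kxq$ and $kxy$.
\end{lemma}

\begin{proof}
Here we keep the normalization $\lambda=1$. The terms of the relation $(kx,ka;\,xq,kq,kb,ky)$ are
\[ [xq,kq][kb,ky],\qquad -[xq,kb][kq,ky],\qquad [xq,ky][kq,kb]. \]
The last two are opposite, because $w_{xq}\equiv w_{kq}$ modulo $w_{kx}$. We can give $[kb,ky][kq,ky]$ either sign by the choice of a generic $u_y$. Choose it so that the first two terms are opposite too. Then $F$ is a diagonal. The other quadruples are a flag on $kxq$, three stars, and $F'=\{kx,ka,ky,xq\}$.

The terms of $(kx,ky;\,xy,xq,kq,ka)$ are
\[ [xy,xq][kq,ka],\qquad -[xy,kq][xq,ka],\qquad [xy,ka][xq,kq]. \]
The first two are opposite. Choose the sign of $\phi_{kxy}(u_q)\phi_{kxy}(u_a)$ so that the last two are opposite as well. Then $F'$ is a diagonal. The other quadruples are one star and flags on $kxy$ and $kxq$.
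\end{proof}

By Lemmas \ref{star} and \ref{fork}, it remains to prove Proposition \ref{lock} for flags.

\subsection{Flags}\label{flags}

We first show that a flag can be held by further flags whose geometry does not degenerate. We then close up this process in a finite graph.

Choose positive numbers
\[\delta_2<c,\qquad \delta_3<c\delta_2,\qquad \delta_4<c^4\delta_2\delta_3/2.\]
A flag is {\em thick} if any two of its vertices have volume $\geq\delta_2$, any three have volume $\geq\delta_3$, and its margin is $\geq\delta_4$. We take these numbers so small that the flag to be locked is thick.

\begin{lemma}\label{child}
Let $(T;km)$ be thick, with $T=kij$. Let $I$ be one of the two open arcs between $u_m$ and $\ker\phi_T$ on the projective line of $\R^5/\langle T\rangle$. There are unit vectors $u_l$ and $u_x$, with $u_l$ representing a point of $I$, and forms on the sixteen triples of $\{k,i,j,m,l,x\}$ that contain $l$ or $x$, such that:
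\begin{enumerate}
\item each set of four vertices containing $l$ or $x$ is balanced by these triples and $T$;
\item $(T;kl)$ and $k(l,i,j,m)$ are held by thick flags whose triangles contain $l$ or $x$. Neither $im$ nor $jm$ is used as an edge.
\end{enumerate}
All the inequalities that involve $l$ or $x$ are strict. We call the flags in (2) the {\em children} of $(T;km)$.
\end{lemma}

\begin{proof}
Take a hyperplane containing $\langle T\rangle$ that represents a point of $I$. By $(*)$ it contains a unit vector $u_l$ at distance $>c$ from the span of any three of the four given vectors. So pairs, triples and sets of four vertices containing $l$ have volumes greater than $c$, $c\delta_2$ and $c\delta_3$ respectively.

Apply $(*)$ in the space of alternating forms on $\R^5/\langle k,l\rangle$. We get $\omega$ of norm one with
\[|\omega(u_y,u_{y'})|>c\,\vol(k,l,y,y')>c^2\delta_3\]
for distinct $y,y'\in\{i,j,m\}$. Choose its sign so that $\omega(u_i,u_j)\phi_T(u_l)<0$, and define three forms by (\ref{omega}). Let $\phi_{ijl}$ be orthogonal at $k$, with a value of the same sign as $\omega(u_i,u_j)$. The gate $T+l$ is then balanced and blocks $T$. Its inputs have margin $>c^2\delta_3$.

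Define the last two forms through $l$ by
\[ \phi_{iml}(u_k)=-\phi_{klm}(u_i),\quad \phi_{iml}(u_j)=1,\qquad \phi_{jml}(u_k)=-\phi_{klm}(u_j),\quad \phi_{jml}(u_i)=-1. \]
This balances the three sets containing $l$, $m$ and two vertices of $T$.

Now add $x$ by Lemma \ref{cut}, with $\eta=c^2\delta_3$. The children are the inputs of $T+l$ and the flags of that lemma. Their margins exceed $c^4\delta_2\delta_3/2$. Pairs and triples containing $x$ have volumes greater than $c$ and $c\delta_2$. So the children are thick.
\end{proof}

Apply the lemma to both arcs, and call the two vertices $l$ and $l'$. By Rule 2, the quadruples $(T;km)$ and $k(i,j,l,l')$ are held by $(T;kl)$, $(T;kl')$, $k(l,i,j,m)$ and $k(l',i,j,m)$. Thus {\em a thick flag is held by its children for the two arcs}.

\begin{proof}[Proof of Proposition \ref{lock}]
Let $F_0$ be the flag to be locked, with triangle $T_0$ and vertex set $Q_0$.

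\head{Finitely many vectors suffice.}
Write each of the new forms in Lemma \ref{child} as $\det(u_a,u_b,u_c,\cdot\,,\tau)$, for some $\tau\in\R^5$. The data of a thick flag, namely four unit vectors and a form of norm one, range over a compact set. The new vectors and the vectors $\tau$ chosen for one thick flag also work for all nearby thick flags, since the inequalities are strict. Hence all these choices can be made in two finite sets: $U$ for the new vectors and $Y=-Y$ for the vectors $\tau$.

\head{A random decoration.}
Let $A=Q_0\sqcup(U\times\{1,\dots,N\})$, where the vertex $(u,t)$ has the vector $u$. Order $A$ linearly. Give each triple $a<b<c$ not contained in $Q_0$ the form $\det(u_a,u_b,u_c,\cdot\,,\tau)$, with $\tau\in Y$ chosen uniformly and independently. The triple $T_0$ keeps its form, and the other triples of $Q_0$ get the zero form.

Fix four vertices and an arc, and condition on these vertices forming a given thick flag. There are at least $N/2-5$ disjoint pairs $l,x$ outside $Q_0$ and outside the flag that have the required vectors. Each pair has the sixteen required forms with probability at least $|Y|^{-16}$, independently of the other pairs. So the probability that no pair works is exponentially small in $N$, while there are only $O(N^4)$ flags. We fix $N$ and a decoration in which every thick flag has both of its extensions from Lemma \ref{child}.

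\head{Removing the unbalanced gates.}
Call a four-element subset of $A$ {\em bad} if it is not balanced and is different from $Q_0$. Define a graph $\widetilde A$ as follows. Its vertices are the pairs $(a,f)$, where $a\in A$ and $f$ assigns a number in $\{1,2,3\}$ to each bad set containing $a$. Two vertices $(a,f)$ and $(b,g)$ are adjacent if $a\neq b$ and $f(X)\neq g(X)$ for every bad set $X$ containing both $a$ and $b$. Vectors and forms are pulled back from $A$.

By the pigeonhole principle, no gate of $\widetilde A$ lies over a bad set. Conversely, let $S\subset S'\subset A$, where $S'$ contains no bad set. Then every complete subgraph of $\widetilde A$ lying bijectively over $S$ extends to one over $S'$. Indeed, each bad set meets $S'$ in at most three points, and an injective numbering of some of them extends to all of them.

Choose a complete subgraph over $Q_0$, identify it with $Q_0$, and delete all other vertices over $Q_0$. Every gate other than $Q_0$ is now balanced by new faces and $T_0$.

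Consider a thick flag of $\widetilde A$ whose vertices form a gate. The six vertices of each of its extensions in $A$ contain no bad set, so the extension lifts to $\widetilde A$. The vertices of each child again form a gate. Hence all descendants of $F_0$ have children in the finite graph $\widetilde A$. Each is held by its children, so all of them are locked.

Finally, write $F_0=(kij;km)$. By induction, none of the quadruples used contains the edge $im$ or $jm$. So we may delete these two edges if they are absent from the given graph, and glue $\widetilde A$ to that graph along $Q_0$.
\end{proof}

\section{Encoding a formula}\label{sec5}

We prove Theorem \ref{main} for $r=4$.

\head{Clauses as gates.}
Take a triangle for each variable of $\Phi$ and a gate for each clause, all disjoint. Assign the literals of each clause to distinct faces of its gate.

For each occurrence of a literal $\ell$ form a sequence $v_1,\dots,v_9$ as follows. The triangle of the variable is $v_1v_2v_3$, the assigned face is $v_7v_8v_9$, and the vertices $v_4,v_5,v_6$ are new. Join $v_i$ to $v_j$ whenever $0<|i-j|\leq3$. Regard the triangles $T_j=v_jv_{j+1}v_{j+2}$, $2\leq j\leq7$, as new variables.

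Let $\Psi$ be the formula with the clauses
\[ \ell\vee\neg T_2,\qquad T_j\vee\neg T_{j+1}\quad(2\leq j\leq6) \]
for all occurrences, together with the clauses of $\Phi$ in which each literal is replaced by its variable $T_7$. The gates of the graph correspond exactly to the clauses of $\Psi$, and the variables of a clause are faces of its gate. Each gate has at least one other face. Such a face is called {\em fixed}, and it belongs to no other gate.

Every solution of $\Psi$ restricts to a solution of $\Phi$. A solution $a$ of $\Phi$ extends to a solution $\hat a$ of $\Psi$, by giving each new variable the truth value of its literal. If $a$ and $b$ are adjacent, then $d(\hat a,\hat b)=O(|\Phi|)$. Indeed, first switch off the chains of the literals that become false, starting from $T_7$. Then change the variable. Then switch on the chains of the literals that become true, starting from $T_2$.

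\head{The decoration.}
Fix eleven vectors in general position on the hyperplane $\lambda=1$. Use three for the vertices of the variables of $\Phi$, four for the vertices of its clauses, one for all $v_5$, one for all $v_6$, and two for the $v_4$, according to the sign of the literal. Give each fixed face a form with value $-1$ in its gate.

Let $T$ be a variable of $\Psi$. If $T+m$ is the gate of a clause, call $m$ a positive or negative {\em port} of $T$, according to the sign of $T$ in that clause. All positive ports have the same vector $u^+$, and all negative ports have the same vector $u^-$. These two vectors give a basis of $\R^5/\langle T\rangle$. We define two forms for $T$:
\[ \bigl(\phi_T(u^+),\phi_T(u^-)\bigr)=\begin{cases}(1,-2)&\text{if $T$ is true},\\(-2,1)&\text{if $T$ is false}.\end{cases} \]
So the gate of a clause is balanced exactly when the clause is satisfied.

Choose a vertex $k\in T$. Add two vertices $p,q$, joined to the three vertices of $T$, with
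\[ u_p=3u_k-u^+-u^-,\qquad u_q=u_k+u^+-u^-. \]
Then $\phi_T(u_p)=1$ for both forms, and $\phi_T(u_q)$ is positive exactly when $T$ is true. Moreover
\begin{equation}\label{between}
u_q\equiv2u^++u_p\equiv-(2u^-+u_p)\pmod{\langle T\rangle}.
\end{equation}
Give the faces through $p$ the value $-1$ in the gate $T+p$. This gate is balanced and blocks $T$. Give the faces through $q$ the values $1,1,-1$ in the gate $T+q$.

\head{Locking the structure.}
For $x\in T$ let $L_x$ consist of the two edges of $T$ at $x$. Apply Proposition \ref{lock}, with separate new vertices each time, to
\begin{enumerate}
\item the three flags of each fixed face in its gate;
\item the six inputs of each gate $T+p$;
\item the quadruples $L_x+xm+xp$, $L_x+xm+kq$ and $L_x+xp+kq$, for each variable $T$, each port $m$ of $T$ and each $x\in T$.
\end{enumerate}
The quadruples in (3) are nondegenerate stars, or forks with base $xkq$. No base is a variable.

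There are $O(|\Phi|)$ applications, and their data belong to a finite list independent of $\Phi$. So the resulting graph $G$ has $n=O(|\Phi|)$ edges, and its vectors and forms come from a fixed finite list.

We now make the decoration generic. Write every form as $\det(u_a,u_b,u_c,\cdot\,,\tau)$, and perturb all vectors $u_x$ and $\tau$ within a small absolute tolerance. We have to avoid the zeros of polynomially many nonzero polynomials, each of bounded degree in a bounded number of variables. This is done in polynomial time by fixing the coordinates one after another, each in a rational grid of polynomial size, so that no polynomial becomes identically zero.

Each solution $s$ of $\Psi$ now gives an admissible decoration, hence a chirotope $\chi_s$. We let $\mathcal A_a$ be the arrangement of $\chi_{\hat a}$. In each $\chi_s$ the quadruples (1)--(3) are locked. By Rule 1, so are the flags $(T;xp)$.

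\head{The upper bound.}
Let $s,s'$ be solutions of $\Psi$ that differ in the variable $T$. Each clause containing $T$ has another true literal, and its gate has a fixed face. So this gate is balanced without $T$. The value of $T$ in $T+p$ does not change sign. All other gates containing $T$ are balanced without $T$, by construction.

Proposition \ref{move} thus connects $\chi_s$ to $\chi_{s'}$ by $O(n)$ flips. Hence $d(\mathcal A_a,\mathcal A_b)\leq Cn^2d(a,b)$.

\head{The lower bound.}
Let $\chi$ be any chirotope obtained from $\chi_{\hat a}$ by flips. It need not come from a decoration, but it has the original signs on all locked quadruples. Declare $T$ to be true if the flag $(T;kq)$ is positive in $\chi$.

We claim that this assignment satisfies $\Psi$. Consider the gate of a clause. The flags of its fixed faces are negative. By Lemma \ref{twelve}, the gate has a positive flag $(T;xm)$ on some variable $T$. Let $\epsilon$ be the sign of the port $m$. Let $z$ be the third edge of $T$, and consider the relation $(L_x;\,z,xm,xp,kq)$, with $L_x$ ordered as in (\ref{d2}). Put $D=[xm,xp]$. The quadruples (3) are locked, so (\ref{between}) gives $[xp,kq]=-\epsilon D$ and $[xm,kq]=\epsilon D$. Also $[z,xm]=[z,xp]=1$. The three terms are therefore
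\[ -\epsilon D,\qquad -\epsilon D,\qquad [z,kq]\,D. \]
Hence $[z,kq]=\epsilon$. This says that the literal of $T$ in the clause is true, which proves the claim.

So each chirotope in the component of $\chi_{\hat a}$ determines a solution of $\Phi$, and a flip changes at most one variable of that solution. The chirotope $\chi_{\hat b}$ determines $b$. The chirotope $-\chi_{\hat b}$ is not in the component, since it has the wrong sign on a locked star. (If $\Phi$ has no clause, lock an arbitrary star.) Therefore $d(a,b)\leq d(\mathcal A_a,\mathcal A_b)$. \qed

\section{Higher rank and consequences}\label{higher}

Order $E$ linearly and add a new least element $0$. For a chirotope $\chi$ of rank $r$ put
\[ \hat\chi(x_0,x_1,\dots,x_r)=\chi(x_1,\dots,x_r)\qquad(x_0<x_1<\dots<x_r). \]
This is a chirotope of rank $r+1$, the Lawrence--Weinberg union of a rank one oriented matroid with $\chi$ (\cite{B}, Section 7.6). It satisfies $\hat\chi(0,\cdot\,)=\chi$. Any flip in rank $r+1$ changes this contraction by at most one flip. Hence the lower bound of Theorem \ref{main} passes to the next rank.

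\begin{lemma}\label{lift}
Let $\chi,\chi'$ differ by a flip at $B$. Suppose that some $z\notin B$ is greater than $\min B$. Then $\hat\chi$ and $\hat\chi'$ are related by flips at the sets $B+x$, $x<\min B$, each used once.
\end{lemma}

\begin{proof}
The two lifts differ exactly on these sets. We look for an order in which to change their signs. A relation containing at most one of them holds for both of its signs. A relation containing two of them has $L=B-b$ for some $b\in B$.

For such an $L$ the two contractions have rank two, and they differ only in the position of $b$. Rotate $b$ from one position to the other without crossing $z$. It crosses the elements $x<\min B$ one at a time, in some order. It suffices to show that this order does not depend on $b$.

Let $x<y<\min B$. Which of $x,y$ is crossed first is decided by the relation $(L;x,y,z,b)$. Up to a common sign its terms are
\[ \chi(y,L)\chi(z,L)\,\hat\chi(z,b,L),\qquad -\hat\chi(y,b,L),\qquad \hat\chi(x,b,L). \]
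Changing $b$ only reorders $B$, which multiplies the three values of $\hat\chi$ by the same sign. The product $\chi(y,L)\chi(z,L)$ does not depend on $b$. Indeed, the relation $(B-b-b';\,b,b',y,z)$ holds for both $\chi$ and $\chi'$, so its last two terms are opposite.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
In rank four, order $E$ so that its last four elements form a locked quadruple. Then every flip used in the upper bound satisfies the hypothesis of Lemma \ref{lift}. So do the lifted flips, with the same $z$. Lift $r-4$ times. Each lift multiplies the number of flips by $O(n)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pspace}]
For fixed $r$ a chirotope has polynomial size, and a sequence of flips can be guessed step by step. By Savitch's theorem the problem is in PSPACE. It is PSPACE-complete to decide whether two solutions of a formula with clauses of at most three literals are connected in its solution graph \cite{GKMP}. Theorem \ref{main} reduces that problem to ours.
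\end{proof}

\begin{proof}[Proof of Corollary \ref{exp}]
We encode the Chinese rings puzzle. Take variables $p_i,q_i,z_i$, $1\leq i\leq s$, and the clauses
\[ p_i\vee q_i,\quad \neg p_i\vee\neg q_i\vee\neg p_{i-1},\quad \neg p_i\vee\neg q_i\vee z_{i-2},\quad \neg z_i\vee\neg q_i,\quad \neg z_i\vee z_{i-1}, \]
omitting those with an index less than $1$. Say that ring $i$ is off, moving or on when $(p_i,q_i)$ is $(1,0)$, $(1,1)$ or $(0,1)$.

Ring $i$ can be moving only if ring $i-1$ is on and all earlier rings are off. Every such move can be carried out, after setting $z_1,\dots,z_{i-2}$ to true. The graph of positions of the puzzle is a path with $2^s$ vertices, the reflected Gray code. So a formula of size $O(s)$ has two solutions at finite distance at least $2^s-1$. Apply Theorem \ref{main}. To obtain every large $n$, add isolated edges to $G$.
\end{proof}

\begin{remark}
None of the arrangements $\mathcal A_a$ is related by flips to a straight one. Indeed, a generic path of real vectors gives flips from a straight chirotope to one with a prescribed sign reversed, and we could reverse a locked sign. So the flip graph stays disconnected if one forgets labels and coorientations. Our lower bounds on distance and complexity, however, are proved for labelled arrangements only.
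\end{remark}

\begin{remark}
We lock only a chosen family of signs, and the arrangements $\mathcal A_a$ may have many tetrahedral cells. Gu and Knauer found an arrangement of rank seven with no simplicial cell \cite{GK}. We do not know whether every arrangement of pseudoplanes has a tetrahedron.
\end{remark}

\end{document}
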